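# Dynamic Time Warping Has a Truly Subquadratic Approximation Scheme

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized $(1+\varepsilon)$-approximation for dynamic time warping over an arbitrary metric in time $O(n^{2-\eta})$. Here $\eta>0$ is an absolute constant, and $\varepsilon$ may be as small as $n^{-\eta}$. Previously, only polynomial approximation factors were known in truly subquadratic time, even on the real line. The same method gives the first truly subquadratic approximation schemes for longest common subsequence and for edit distance with metric costs.

## 1. Introduction

Let $P=(p_1,\dots,p_{n_1})$ and $Q=(q_1,\dots,q_{n_2})$ be sequences in a metric space, and let $n=n_1+n_2$. A *traversal* is a path from $(1,1)$ to $(n_1,n_2)$ in the grid with steps $(1,0),(0,1),(1,1)$. Its cost is the sum of $d(p_i,q_j)$ over its vertices. The dynamic time warping distance $\mathrm{DTW}(P,Q)$ is the least cost of a traversal.

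### Previous results

**DTW.** Exact computation needs time $n^{2-o(1)}$ under SETH [1, 6]. Bringmann, Fischer, van der Hoog, Kipouridis, Kociumaka and Rotenberg [5] studied the exact dynamic problem. They pointed out that for constant-factor approximation, even of the static problem, neither a truly subquadratic algorithm nor a lower bound was known.

The best general trade-off is Kuszmaul's factor $O(n^\xi)$ in time $\tilde O(n^{2-\xi})$, for well-separated tree metrics and for reals of polynomial aspect ratio [13]. Fast approximation schemes are known for restricted curves [3]. Wang [19] showed that *deterministic* truly subquadratic algorithms must lose a polynomial factor, under the Gap Block Disjointness hypothesis of [2].

**Longest common subsequence (LCS).** Mao and Rubinstein [15] gave an approximation scheme running in time $n^2/2^{\log^{\Omega(1)}n}$. In truly subquadratic time, the best factor for general alphabets is $n^{o(1)}$ [16].

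**Edit distance.** For unit costs and fixed $\varepsilon$, there is an $n^{1+o(1)}$-time scheme [17]. For metric costs, truly subquadratic algorithms achieve factors $3+\varepsilon$ [7, 14] and $3$ [10]. Gorbachev [10] asks for an approximation scheme in that setting.

### New results

We use a real RAM on which a distance or edge weight is evaluated in constant time.

**Theorem 1.** There are an absolute constant $\eta>0$ and a randomized algorithm with the following guarantee. For any metric and any $\varepsilon\in[n^{-\eta},1]$, it runs in time $O(n^{2-\eta})$ and, with high probability, outputs a traversal of cost at most $(1+\varepsilon)\mathrm{DTW}(P,Q)$.

**Theorem 2.** With the same time, success probability and range of $\varepsilon$, one can compute:

- (a) a $(1+\varepsilon)$-approximation of edit distance with arbitrary metric costs;
- (b) a corner-to-corner path within additive error $\varepsilon n$ of optimal, in any such grid with edge weights in $[0,1]$;
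- (c) a common subsequence of length at least $(1-\varepsilon)\mathrm{LCS}$, over any ordered alphabet.

By [19], Theorem 1 cannot be derandomized under the hypothesis of [2]. The constant $\eta$ given by the proof is extremely small, and the algorithm is not practical.

### Outline and sources of ideas

As in [5], we represent pieces of the grid by Monge distance matrices. We then inspect only a polynomially small fraction of them.

- Section 3 ignores running time and shows how to save any fixed power of a logarithm in the amount inspected.
- Section 4 applies that result to instances of *constant* size inside a recursion. The saving beats the overhead at every level, and so becomes polynomial.
- Sections 5 and 6 reduce DTW to this setting.

The search for a scale at which a path is regular is inspired by [15]. Repeated refinement of coarse estimates also appears in [17]. The entropy argument in Section 3 is the correlation-rounding idea of [18]. Lemma 6 adapts the offline incremental shortest-path method of [11]. The random pivots of Lemma 7 are in the spirit of [9], and Lemma 10 adapts [8].

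## 2. Layered graphs with hidden tiles

A *layered graph* of length $\ell$ has linearly ordered finite layers $V_0,\dots,V_\ell$. It has an edge of finite weight from every vertex of $V_{t-1}$ to every vertex of $V_t$. It is *nearly Monge* if its edge weights satisfy

$$d(x,y)+d(x',y')\le d(x,y')+d(x',y)+1\qquad(x\le x',\ y\le y'),\tag{1}$$

and *Monge* if this holds without the $+1$. Two paths that change order can be uncrossed at a single pair of edges. Hence (1) also holds for distances between any two layers.

If weights are nonnegative and $x'\le x\le x''$, then

$$d(x,y)\le\max\{d(x',y),d(x'',y)\}+\min_{y_0}d(x,y_0)+1,\tag{2}$$

where $y_0$ ranges over the layer of $y$. To see this, apply (1) with $x'$ if $y_0\le y$, and with $x''$ otherwise. We also use (2) with time reversed.

**Lemma 3.** Let $Y$ be an ordered set of size $k$, and let each $x\in X$ have an interval $F(x)\subseteq Y$. One can partition $\{(x,y):y\in F(x)\}$ into rectangles $X'\times Y'$, and specify which rectangles each interval $I\subseteq Y$ *needs*, so that:

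- each $x$ and each $y$ occurs in $O(\log 2k)$ rectangles;
- each interval needs $O(\log 2k)$ rectangles;
- if $y\in I\subseteq F(x)$, then $I$ needs the rectangle containing $(x,y)$.

*Proof.* Build a balanced binary tree of intervals on $Y$. For a tree interval $Y'$, let $X'$ consist of those $x$ for which $Y'$ is a maximal tree interval inside $F(x)$. Let $I$ need this rectangle if $I$ meets $Y'$ and does not contain the parent of $Y'$. An interval then needs at most four rectangles per tree level. ∎

A *tiled instance* is a Monge layered graph with known weights $a$, together with disjoint rectangles of edges $T=X\times Y$, called *tiles*, on which $0\le a\le1$. Each tile has a known price $\mu(T)\ge1$ and a hidden nonnegative Monge matrix $m_T$. The true weights are $w=\min(a,m_T)$ on $T$, and $w=a$ off the tiles. *Opening* $T$ gives access to $m_T$. Accessible entries can be read in $\tilde O(1)$ time.

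For bookkeeping, each tile has a *hub*, with edges of weight $1/2$ from all of $X$ and to all of $Y$. Hubs do not change distances between vertices. A *node* is a vertex or a hub. The *size* of the instance is the number of nodes and hub edges.

**Theorem 4.** There are constants $\Lambda,C,\delta>0$ and a randomized algorithm as follows. Its input is a tiled instance of size $s$, total price $\mu$ and length $\ell$ a power of $\Lambda$, together with $\varepsilon>0$ and initial values $f(u)\in\mathbb R\cup\{\infty\}$ on the nodes. With probability at least $0.9$, it returns, simultaneously for all nodes $z$, an upper bound on $\min_u(f(u)+d_w(u,z))$ with error at most $\varepsilon\ell$. It takes time $\tilde O(s\sqrt\ell)$ and opens tiles of total price at most

$$4\mu^{1+\delta/12}\,\ell^{-\delta}\varepsilon^{-C}.\tag{3}$$

## 3. Saving any power of a logarithm

This section uses a simpler model and allows unlimited computation.

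A *$(K,\beta)$-instance* is a nearly Monge layered graph of length $N=2^\beta$, with at most $2^{K\beta^2}$ vertices per layer and known weights $a\ge0$. It has disjoint rectangular tiles on which $a\le K$, with nonnegative prices summing to $\mu$. A set $E$ of tile edges is hidden. The true weight $w$ is $0$ on $E$ and $a$ elsewhere. Opening $T$ reveals $E\cap T$. An estimate is *sound* if it is at least the corresponding value of $d_w$.

**Lemma 5.** Fix an integer $j\ge0$ and $K\ge1$, and let $\beta$ be a sufficiently large power of two. Every $(K,\beta)$-instance has a randomized strategy that outputs a table $U$ on $V_0\times V_N$ such that, for every $E$:

1. the expected price paid is at most $\beta^{-j/100}\mu$;
2. all entries are sound, except with probability $2^{-K\beta}$;
3. $\mathbb E\,(U(x,y)-d_w(x,y))_+\le N/K$ whenever $d_a(x,y)\le KN$.

*Proof.* For $j=0$, open everything. We pass from $j$ to $j+1$, with $O(\cdot)$ depending on $j$ and $K$. We may assume that $\mu>0$ and that a pair as in item 3 exists.

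Over $t$ edges, $d_w$ lies in $[\max(0,d_a-Kt),d_a]$. We truncate all estimates to this interval. For a table $U$ indexed by the endpoints of segments, $U(\sigma)$ denotes the sum of its entries along a path $\sigma$.

**Reduction to a prior.** Let an adversary choose $E$ and a pair $(x,y)$ as in item 3. Define the loss as

$$\frac{\text{price}}{\beta^{-(j+1)/100}\mu}+2^{K\beta}\,\mathbf 1[U\text{ is not sound}]+\frac KN\,(U(x,y)-d_w(x,y))_+ .$$

By the minimax theorem, it suffices to achieve expected loss at most $1/2$ against each known distribution of $(E,x,y)$. Fix such a distribution. Let $\pi$ be a shortest $w$-path from $x$ to $y$. Then $a(\pi)\le2KN$.

**The inner strategy.** Apply the induction hypothesis, with parameters $(100K^3,\beta/2)$, separately on the aligned segments of length $\sqrt N$. The resulting table $U'$ is sound except with probability $2^{-2K\beta}$.

At most a $2K/(100K^3)$ fraction of the segments of $\pi$ violate the condition of item 3, and each has error at most $K\sqrt N$. Thus, for any fixed hidden set and path $\pi$ with $a(\pi)\le 2KN$,

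$$\mathbb E\sum_S\big(U'(\pi|_S)-w(\pi|_S)\big)_+\le0.03N/K.\tag{4}$$

**Scales.** Let $\lambda$ and $J$ be the largest powers of two not exceeding $\beta^{1/50}$ and $\sqrt\beta$, respectively. Then $J\ge\lambda^{24}$. Put

$$m=\lambda^5,\qquad\Gamma=2^{\beta/(2J)},\qquad\ell_k=\sqrt N\,\Gamma^k\quad(0\le k\le J).$$

A *$k$-step* is an aligned segment of length $\ell_k$. A *$k$-window* is an aligned block of $m$ such steps.

### Stage 1: sample until sampling stops helping

We construct tables $U_k$ for the $k$-steps, starting with $U_0=d_a$.

The *slack* of a path in a $k$-window is its $U_k$-cost there, minus the true distance between its ends there. Every possible value of $\pi$ is a shortest path for some hidden set. Its slack therefore has absolute value at most $2Km\ell_k$.

A *round* does the following for every $(k+1)$-step $S$.

- For each possible endpoint pair $P$, draw $\sigma_P$ from the current posterior of $\pi|_S$, conditioned on having endpoints $P$.
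- Open all tiles in $\beta^5$ independent uniform $k$-windows of $S$.
- Use these windows to form an unbiased estimate $G(P)$ of the total slack of $\sigma_P$.

By Hoeffding's inequality, all estimates in a round have error at most $\ell_{k+1}/J$, except with probability $2^{-\beta^3}$.

The true endpoint pair $P_S$ of $\pi|_S$ has entropy at most $2K\beta^2$. Consider the mutual information between $P_S$ and the outcome of a round, given the preceding history. By the chain rule, one of the first $O(\beta^2J^2)$ rounds has this information at most $J^{-2}$ on average over $S$. Its index is determined by the prior. Let $\mathcal H_k$ be the history before that round. Stop after that round, and set

$$U_{k+1}(P)=U_k(\sigma_P)-G(P)+\ell_{k+1}/J.$$

For impossible pairs use $d_a$. When the Hoeffding bounds hold, $U_{k+1}(P)$ is at least a sum of true distances across consecutive windows, and so is sound.

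Let $\sigma$ be an independent sample from the posterior of $\pi$ given $\mathcal H_k$. We have $\mathbb E\,U_k(\sigma_{P_S})=\mathbb E\,U_k(\pi|_S)$. By Pinsker's inequality, replacing $P_S$ by a conditionally independent copy changes $\mathbb E\,G(P_S)$ by $O(\ell_{k+1}/J)$ on average over $S$. After this replacement, the expectation is the expected slack of $\sigma$ in $S$. Therefore

$$\mathbb E\,U_{k+1}(\pi)\le\mathbb E\,U_k(\pi)-\mathbb E[\text{total slack of }\sigma]+O(N/J).$$

Let $q_k$ be the expected fraction of $k$-windows in which $\sigma$ has slack at least $\ell_k$. Slack is nonnegative when $U_k$ is sound. Since $U_0(\pi)\le2KN$ and $U_J\ge0$, summing gives $\sum_{k<J}q_k=O(m)$.

Call a path *tame* in a $k$-window if each of its $k$-steps there has $a$-cost at most $\lambda\ell_k$. Let $p_k$ be the expected fraction of $k$-windows in which $\pi$ is not tame.

Consider the maximal dyadic intervals on which the $a$-cost of $\pi$ exceeds $\lambda$ times the length. They are disjoint, with total length at most $2KN/\lambda$. A window where $\pi$ is not tame either lies in one of them or contains one with length in $[\ell_k,m\ell_k)$. These ranges are disjoint for different $k$, so $\sum_{k<J}p_k\le2KJ/\lambda+m$.

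We can therefore fix $k<J$ with

$$q_k=O(m/J),\qquad p_k=O(1/\lambda).\tag{5}$$

The strategy runs Stage 1 only up to $\mathcal H_k$, at expected price $\beta^{O(1)}\mu/\Gamma$. From now on, "posterior" means conditioned on $\mathcal H_k$ alone. We drop the prefix $k$, and measure costs in multiples of $\ell_k$ until the final error estimate.

### Most paths through a tile resemble many others

**Cells.** Fix a step. Call a pair $(x,y)$ of its endpoints *cheap* if $d_a(x,y)\le3\lambda$.

For a source $x$ of a cheap pair, let $\mathrm{hi}(x)$ be the largest target of a cheap pair with source at most $x$. Let $\mathrm{lo}(x)$ be the smallest target of a cheap pair with source at least $x$. Both functions are nondecreasing. By (1), $x$ reaches both $\mathrm{lo}(x)$ and $\mathrm{hi}(x)$ at cost at most $6\lambda+1$. Applying (1) again, $x$ reaches every target of a cheap pair in $[\mathrm{lo}(x),\mathrm{hi}(x)]$ at cost at most $11\lambda$.

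For $c=1,2,\dots$, let $z_c$ be the value of $\mathrm{hi}$ at the least unassigned source. Assign to *cell* $c$ all unassigned sources with $\mathrm{lo}(x)\le z_c$. A source in cell $c$ satisfies

$$z_{c-1}<\mathrm{lo}(x)\le z_c\le\mathrm{hi}(x)\le z_{c+1},$$

where undefined terms are omitted. Give a cheap pair $(x,y)$ the cell of $x$, and a *side* according to whether $y\ge z_c$. Within one cell and side, write $(x,y)\succeq(x',y')$ if $y'$ lies weakly between $z_c$ and $y$. This is a linear preorder, and we have:

- **(C1)** If the cells of two cheap pairs differ by at least 2, their sources and their targets are strictly ordered as their cells are.
- **(C2)** If $(x,y)\succeq(x',y')$, then $d_a(x,y')\le11\lambda$.
- **(C3)** If two tame paths use the same tile in this step, the start of either and the end of the other form a cheap pair. By (C1), their cells differ by at most 1.

For (C3), switch paths using an edge of the rectangular tile.

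**Peaks.** Fix a window. Let $D$ be the posterior restricted, without renormalizing, to paths tame in it. Write $c_i(\sigma)$ for the cell of $\sigma$ in step $i$, and define the real interval

$$I_i(c)=\big[D(c_i\le c-2),\ D(c_i\le c+1)\big].$$

Then $\sum_c|I_i(c)|\le3$. By (C1), both $I_i(c_i(\sigma))$ and $I_{i+1}(c_{i+1}(\sigma))$ contain the $D$-mass of paths weakly left of $\sigma$ at the layer shared by the two steps. So these intervals intersect.

The *peak* $p$ of $\sigma$ is its first step with an interval of maximum length. Every interval of $\sigma$ lies in $\hat I_p(c_p(\sigma))$, where $\hat I$ is the concentric $(2m+1)$-fold dilation of $I$. Hence, for every step $i$, the pair $(p,c_p(\sigma))$ belongs to $\mathcal L_i(c_i(\sigma))$, where

$$\mathcal L_i(c)=\{(p,c'):I_i(c)\subseteq\hat I_p(c')\}.$$

For fixed $i$, the intervals $I_i(c)$ contain disjoint subintervals of lengths $D(c_i=c)$. So the paths whose interval lies in a given $\hat I$ have mass at most $|\hat I|$. It follows that $\int|\mathcal L_i(c_i(\sigma))|\,dD\le3m(2m+1)$.

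Call step $i$ of $\sigma$ *regular* if $\sigma$ is tame in the window and this list has size at most $\lambda m^2$. By (5) and Markov's inequality, the expected fraction of irregular steps of $\pi$ is $O(1/\lambda)$.

**Domination.** Suppose $\sigma$ uses a tile $T$ in a regular step $i$. Its *signature* at $T$ consists of its peak $p$, its cell and side at $p$, and the integer part of its $U_k$-cost strictly between steps $i$ and $p$. By (C3), each tile admits $O(\lambda m^2\cdot\lambda m)=O(\lambda^{17})$ signatures.

For paths with the same signature at $T$, say that $\sigma$ *dominates* $\sigma'$ if, at step $p$, we have $\sigma'\succeq\sigma$ when $p>i$, and $\sigma\succeq\sigma'$ when $p\le i$. Put

$$\tau_T=\lambda^{-18}N\mu(T)/\mu.$$

Call a use of $T$ by $\pi$ *typical* if its step is regular and the paths dominating $\pi$ at $T$ have posterior mass at least $\tau_T$.

In a linear preorder, the elements whose upper set has mass below $\tau_T$ have total mass at most $\tau_T$. Summing over signatures and tiles, and adding the irregular steps, shows that

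$$\pi\text{ has }O(N/\lambda)\text{ atypical uses of tiles in expectation.}\tag{6}$$

### Stage 2: open the tiles that look useful

Divide each window into $\lambda^3$ *probes* of $\lambda^2$ steps. Select each probe independently with probability $1/\lambda$. Run the inner strategy on the selected probes, obtaining $U'$. For the analysis, regard $U'$ as defined everywhere, independently of the selection.

Call a path $\sigma$ *promising* in a window if its ends there can be joined at cost at least 1 below its $U_k$-cost. The joining chain may use $d_a$, entries of $U_k$, and entries of $U'$ from selected probes. *Flag* a tile $T$ if the paths that use $T$ and are promising in its window have posterior mass at least $\tau_T$.

Now run the inner strategy on all segments, keeping only the flagged tiles and giving every other edge its weight $a$. Call the result $U''$. Output the costs of the cheapest chains of $U_k$-entries and $U''$-entries. The output is sound except with probability $O(2^{-2K\beta})$.

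**Price.** When the tables are sound, a promising path has slack at least 1. A path uses at most one tile per edge. So the expected total price of flagged tiles is at most

$$\lambda^{18}\mu\,\big(q_k+O(2^{-2K\beta})\big)=O(\mu/\lambda).$$

Stage 2 therefore has expected price $O(\beta^{-j/100}\mu/\lambda)$.

**Error.** Call a probe *good* if the $U'$-cost of $\pi$ there is at least $16\lambda$ below its $U_k$-cost.

Suppose $\pi$ uses $T$ typically in step $i$, and a selected good probe lies strictly between $i$ and its peak $p$. We claim that $T$ is flagged. Any $\sigma$ dominating $\pi$ can switch to $\pi$ in the earlier of these two steps, and switch back in the later one. By (C2) and (C3), the two steps then cost at most $14\lambda$. Since the signatures agree, the $U_k$-cost between them rises by at most 1. The probe saves $16\lambda$. Thus every such $\sigma$ is promising, which proves the claim.

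In a window where $\pi$ is tame, all but $2\lambda^2+1$ good probes are separated from the peak by at least $\lambda^2$ other good probes. One of those is selected, except with probability $e^{-\lambda}$. Together with (6), this shows that the good probes contain $O(N/\lambda)$ unflagged tile edges of $\pi$ in expectation.

Return to the original cost scale. Follow $\pi$ using $U''$ on good probes and $U_k$ on the others. On the others, $U_k$ exceeds $U'$ by at most $16N/\lambda$ in total. Each unflagged tile edge adds at most $K$. Applying (4) to both inner runs bounds the expected positive error by $0.06N/K+O(N/\lambda)$.

The expected loss is $0.06+o(1)\le1/2$. ∎

## 4. Proof of Theorem 4

### 4.1 Setup

Let $1/\theta$ be a large absolute integer, and let $\beta$ be a power of two that is sufficiently large in terms of $\theta$. Put

$$B=2^\beta/\theta,\quad L=\beta^3,\quad M=(B+1)L,\quad\Lambda=3M,\quad\delta=1/\log_2\Lambda.$$

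In this section, $O(\cdot)$ hides constants independent of $\theta$ and $\beta$. The $\tilde O$ in running times may depend on them. We choose $C\ge1$ in Section 4.5.

There are two base cases. Both multiply vectors by Monge matrices using SMAWK [4], in total time $\tilde O(s)$.

- If $\varepsilon\ge1$, use the weights $a$ and open nothing.
- If $\varepsilon<1$ and $\varepsilon\ell<2\Lambda$, open everything. This obeys (3), because $\ell^\delta\varepsilon^C\le(\varepsilon\ell)^\delta\le4$.

Otherwise put $\varepsilon'=\varepsilon/(1-\theta^2/3)$, and cut the instance into $\Lambda$ *units* of length $\ell/\Lambda$. Rescale costs so that $\varepsilon'\ell/\Lambda$ becomes 1. The allowed error is now $(3-\theta^2)M$. Moreover $a-w\le1/2$, so $w$ is nearly Monge. Rerouting a tile edge through its hub costs at most 1.

A *region* $Z$ is a set of nodes. It defines a subinstance on its vertices, which keeps a tile only if the hub is in $Z$. All other edges have weight $a$. Write $\mu(Z)$ for its price. We count the hubs of a path's tile edges among the nodes of the path. Thus a path *lying in* $Z$ keeps its cost there.

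A *call of accuracy $\zeta$* is a recursive call on a region of one unit with parameter $\zeta\varepsilon'$. Its error is at most $\zeta$. We repeat each call $\beta^3$ times and take coordinatewise medians. There will be $2^{O(\beta^2)}$ calls, so we may assume that all are correct. Calls can also run backward in time.

A *sweep* passes values through consecutive units by such calls. It suffices to solve the following task.

> **Task.** Given initial values on the first layer of $M$ consecutive units, compute the values on the last layer with error at most $(1-\theta^2)M$.

Indeed, sweep through all $3M$ units with accuracy 1. At the end of the middle third, take the minimum with the answer to the task for that third. A path crossing the whole middle third incurs error at most $(3-\theta^2)M$. Every other path incurs error at most $2M$.

We now solve the task, after deleting nodes that are unreachable from finite initial values. Number the unit boundaries $0,\dots,M$. Let $t(z)$ be the time of a node, measured in units.

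### 4.2 Reduced costs and searches

Sweep with accuracy 1, obtaining values $\phi$. On boundary $i$ put $\psi=\phi-i$. For a node $z$ inside a unit, put $\psi(z)=\min_x(\psi(x)+d_w(x,z))$, with $x$ on the preceding boundary. We know $\psi$ exactly on boundaries and to within 1 elsewhere.

Let $r$ denote costs and distances for the reduced weights $w(u,v)+\psi(u)-\psi(v)$. Let $r_Z$ be the version in a region $Z$. The guarantees of the calls give two facts:

- all reduced weights are nonnegative;
- each vertex on boundary $i\ge1$ is at reduced distance at most 1 from some vertex on boundary $i-1$. Iterating gives its *default path*.

Let $r_0(y)$ be the reduced distance from boundary 0 to $y$. On the last boundary, the sweep has error exactly $M-r_0(y)$. So we only need to improve the answer when $r_0(y)<\theta^2M$. For the analysis, fix such a $y$ and a shortest path $\pi$ to it, with boundary vertices $\pi_i$. The algorithm does not depend on $y$.

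A *search* in $Z$ is a sweep for reduced costs. Given initial values $f$ and accuracy $\zeta\le1$, it returns $g$ with

$$\min_u\big(f(u)+r_Z(u,z)\big)\le g(z)\le\min_u\big(f(u)+r_Z(u,z)+\zeta(t(z)-t(u))\big)+4.$$

The 4 covers partial units and the uncertainty in $\psi$ at both ends.

**Lemma 6.** Let $Z$ be a region within $L$ consecutive units. Let $S_1\subseteq S_2\subseteq\cdots$ be $2^{O(\beta^2)}$ subsets of the first layer. Let $\zeta\in\{\theta,1\}$ and $\kappa\ge\zeta L$. We can *accept*, for each $i$, a set of nodes that includes every $z$ with $r_Z(S_i,z)\le\kappa$, and includes only nodes with $r(S_i,z)\le4\kappa$. Each node takes part in $O(\beta^4)$ searches of accuracy $\zeta$.

*Proof.* Pad to $2^k-1$ sets, with $k=O(\beta^2)$. Put $\tau=\kappa/k$ and $g_i=\min(5\kappa,r_Z(S_i,\cdot))$. We compute estimates $\hat g_i$ by bisection, starting from $\hat g_0=5\kappa$ and $\hat g_{2^k}=0$.

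Let $i$ be the midpoint of an index interval $(i^-,i^+)$. Call $z$ *active* if $\hat g_{i^-}(z)-\hat g_{i^+}(z)>\tau$. For inactive $z$, set $\hat g_i(z)=\hat g_{i^-}(z)$.

Search in the active region, with initial value 0 on $S_i$. Any other active node $v$ starts at the minimum of $\hat g_{i^-}(v)$ and the values $\hat g_{i^-}(u)+\bar r(u,v)$ over its inactive in-neighbours $u$. Here $\bar r$ is the upper bound on the reduced edge weight obtained from the known weights and our knowledge of $\psi$. Its error is at most 3, and the minima are computed by SMAWK. Truncate the result of the search to $[\hat g_{i^+},\hat g_{i^-}]$.

We claim that, at bisection depth $e$,

$$g_i(z)\le\hat g_i(z)\le g_i(z)+\zeta t(z)+e(\tau+8),$$

with time measured from the first layer. The lower bound holds because all initial values are at least $g_i$.

For inactive nodes, the upper bound holds with 8 to spare, since $\hat g_{i^-}\le\hat g_{i^+}+\tau$. For active $z$ with $g_i(z)<5\kappa$, take a shortest path from $S_i$. If it has no inactive node, the search guarantee suffices. Otherwise start from its last inactive node. We lose at most 1 if that node is a hub, 3 from $\bar r$, and 4 plus the time term from the search. Truncation preserves both bounds.

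The final error is at most $2\kappa+8k\le3\kappa$. Accept when $\hat g_i\le4\kappa$. The estimates decrease in $i$, so a node is active in at most $5k$ intervals per depth. ∎

### 4.3 Markers and bundles

We first identify vertices with cheap continuations. Put $h=0$ on boundary $M$. Going backward, estimate $\min_v(r(x,v)+h(v))$ over the next boundary with error at most 1. Let $h(x)$ be the maximum of 0 and this estimate minus 2. Call $x$ *alive* if $h(x)=0$.

Each $x$ before the last boundary has a successor $v$ with $r(x,v)+h(v)\le h(x)+2$. So an alive vertex has a forward path whose first $k$ units cost at most $2k$, for every $k$.

On the other hand, $h(\pi_i)-h(\pi_{i-1})+r(\pi_{i-1},\pi_i)$ is nonnegative, and is at least 1 if $\pi_{i-1}$ is not alive. Summing shows that at most $\theta^2M$ of the $\pi_i$ are not alive.

**Lemma 7.** For a unit, we can find at most $2^{6\beta^2}$ alive vertices on its first layer (*markers*), and at most as many disjoint regions (*bundles*), with these properties.

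- Except with probability $2^{-\beta^2}$, every bundle has price at most $2^{-\beta^2}\mu$.
- Suppose a path of reduced cost at most 1 crosses the unit from an alive $x$ to $v$. Then it lies in a bundle, or there are a marker $p$ and a vertex $x'\le p\le x$ with $r(x',v)\le19$.

Each node takes part in $O(\beta^2)$ searches of accuracy 1.

*Proof.* Recurse on pairs $(Z,X)$, starting with the whole unit and its alive sources. Make $Z$ a bundle at depth $6\beta^2$, or when $\mu(Z)=0$. Searches within a unit have error at most 5.

To split $(Z,X)$, pick a hub $z\in Z$ with probability proportional to its price, and search backward from it. Let $p$ be the least vertex of $X$ with estimate at most 12, and make it a marker. If there is none, put $p=\infty$.

Let $Z^-$ be the nodes whose estimated distance from $X_{<p}$ is at most 7. Let $Z^+$ be the remaining nodes whose estimated distance from $X_{\le p}$ exceeds 17, with $Z^+$ empty if $p=\infty$. Recurse on $(Z^-,X_{<p})$ and $(Z^+,X_{>p})$.

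Consider a path as in the statement that lies in $Z$ and starts at $x\in X$. Each of its nodes is within distance 2 of both ends. If $x<p$, it lies in $Z^-$. If $x=p$, take $x'=p$. If $x>p$, either it lies in $Z^+$, or one of its nodes is within distance 17 of $X_{\le p}$. The latter gives the required $x'$.

For the prices, let $f_c(u)$ be the least $x\in X$ with $r_Z(x,u)\le c$, or $\infty$ if there is none. Nodes $u\in Z^-$ satisfy $f_7(u)<f_7(z)$. Nodes $u\in Z^+$ satisfy $f_{12}(u)>f_{12}(z)$. So each ratio $\mu(Z^\pm)/\mu(Z)$ is stochastically dominated by a uniform variable on $[0,1]$. The expected sum of squared prices therefore shrinks by a factor $2/3$ per level, to at most $2^{-3\beta^2}\mu^2$. Apply Markov's inequality. ∎

Apply Lemma 7 to every unit in both time directions, aborting if a bundle is too expensive. Then perform a sweep that, in each unit, takes the minimum of an accuracy-1 call on the whole unit and accuracy-$1/2$ calls on all bundles.

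If $\pi$ lies in a bundle in at least $\theta M$ units, this sweep has error at most $(1-\theta/2)M$ at $y$, as required. Assume from now on that it does not.

Call an interior boundary $i$ *good* if $\pi_i$ is alive and, in both adjacent units, $\pi$ costs at most 1 and lies in no bundle. All but $O(\theta M)$ boundaries are good. At a good boundary, let $p_i$ be the largest marker at most $\pi_i$. Lemma 7 and (2) give

$$r(\pi_{i-1},p_i)\le22,\qquad r(p_i,\pi_{i+1})\le22.\tag{7}$$

Here the first bound uses the default path of $p_i$, and the second uses that $p_i$ is alive.

### 4.4 An instance of constant size

Do the following for every offset $o\in\{0,\dots,L-1\}$. The boundaries $o,o+L,\dots,o+BL$ are *checkpoints* $0,\dots,B$. Consecutive checkpoints enclose a *block*. We consider only markers on checkpoints. For some offset, all but $O(\theta B)$ checkpoints are good for $\pi$.

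**Crude distances.** For markers $u,v$, with $v$ lying $\Delta\ge1$ blocks after $u$, we compute $A(u,v)\in\{\Delta,\dots,27B\}\cup\{\infty\}$ such that

$$r(u,v)\le L\,A(u,v),\qquad A(u,v)\le18\big(r(u,v)/L+\Delta\big)\ \text{ if }r(u,v)\le BL.\tag{8}$$

Process the blocks in order. For every marker $u$ and integer budget $0\le b\le3B$, maintain a *right front* $F_t(u,b)$ on checkpoint $t$. On the checkpoint of $u$, this front is $u$.

For each power of two $k\le3B$, apply Lemma 6 to the block with $\zeta=1$ and $\kappa=kL$. The source sets are the prefixes of the layer that end at current fronts. Let $R_k(x)$ be the rightmost vertex on the next checkpoint accepted for the prefix ending at $x$. Set

$$F_{t+1}(u,b)=\max_{k\le b}R_k(F_t(u,b-k)),$$

with missing values equal to $-\infty$. Define left fronts symmetrically. Let $A(u,v)=9b$ for the least $b$ such that $v$ is at least the left front and at most the right front. If there is no such $b$, let $A(u,v)=\infty$.

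Round each block cost of a shortest $u$–$v$ path up to $kL$, with $k\ge1$ a power of two. The path stays between the corresponding fronts. So a budget of at most $\Delta+2r(u,v)/L$ suffices, which gives the second inequality of (8).

For the first, every $v\le R_k(x)$ is within distance $6kL$ of the prefix ending at $x$. Indeed, the default path of $v$ either comes from that prefix or crosses a path of cost at most $4kL$ from it to $R_k(x)$. By induction, every $v\le F_t(u,b)$ is within distance $6bL$ of some $u'\le u$. The symmetric statement holds for left fronts. Since $u$ is alive and $b\ge\Delta$, (2) gives $r(u,v)\le6bL+2\Delta L+1\le9bL$.

**Rectangles.** In each block, apply Lemma 6 backward, with $\zeta=1$, to the prefixes and to the suffixes of the target markers. Let $I_\kappa(z)$ be the smallest interval of markers containing every $v$ such that $z$ is accepted both for the prefix ending at $v$ and for the suffix starting at $v$. This interval contains all target markers within distance $\kappa$ of $z$. Each of its elements lies between markers within distance $4\kappa$ of $z$.

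Apply Lemma 3 to the source markers, with $F(x)=I_{10L}(x)$. By (2) and the default paths, $r\le42L$ on each resulting rectangle $T$. Let $Z_T$ be the set of nodes $z$ for which $I_{2L}(z)$ needs $T$. Each node lies in $O(\beta^2)$ of these regions.

Suppose a path of cost at most $L$ crosses the block from marker $x$ to marker $v$. Each of its nodes $z$ satisfies $v\in I_{2L}(z)\subseteq F(x)$. So the path lies in $Z_T$, where $T$ is the rectangle containing $(x,v)$.

**Opening a rectangle.** Give $T$ the price $\mu(Z_T)$. To open it, apply Lemma 6 in $Z_T$ with $\zeta=\theta$ and $\kappa=\theta L$ three times: forward from prefixes of source markers, forward from suffixes, and backward from the whole last layer.

*Certify* $(x,v)\in T$ if $v$ is accepted for both the prefix and the suffix at $x$, and $x$ is accepted in the backward run. Every pair with $r(x,v)\le\theta L$ is certified. By (2), every certified pair has $r(x,v)\le9\theta L$. Fixing the randomness of these runs in advance defines a hidden set $E$ of certified pairs.

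Let $D_E(v)$ be the least cost of a sequence of markers ending at $v$, under the following charges. Starting at checkpoint $t$ costs $t$, a pair in $E$ costs 0, and any other pair costs $A$.

If $D_E(v)\le B/8$, then (8) and the default paths give

$$r_0(v)\le L(B/8+1+9\theta B)\le M/4.\tag{9}$$

For a suitable offset, follow the markers $p_i$ through all good checkpoints. By (7), two consecutive ones form a pair in $E$, unless they skip a bad checkpoint or $\pi$ costs more than $\theta L/2$ between them. These exceptions span $O(\theta B)$ blocks. By (7) and (8), the last such marker $v^*$ satisfies

$$D_E(v^*)=O(\theta B)\le B/600.\tag{10}$$

**Lemma 8.** Fix $j$, and let $\beta$ be sufficiently large in terms of $j$ and $\theta$. In constant time we can find a randomized decision tree that opens at most a $\beta^{-j}$ fraction of the rectangles by price. For every $E$, except with probability $1/(100L)$, it accepts all markers with $D_E\le B/600$ and none with $D_E>B/8$.

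*Proof.* Round the prices up to multiples of their average, which at most doubles their sum. After normalizing prices, the requirement depends only on $A$, the rectangles and the rounded prices. These range over a fixed finite set. If a suitable tree exists, linear programming over the finitely many deterministic trees finds one. In proving existence, we may therefore use the distances $r$, although the algorithm does not know them.

Form a layered graph on the checkpoints. Keep the markers, and the checkpoint vertices of their default paths and of one shortest path between each pair of markers. Keep an arbitrary vertex in any remaining empty layer. The width is $2^{O(\beta^2)}$.

Give this graph weights $a^*=18(r/L+1)$. They are nearly Monge, and at most 774 on rectangles. Let $d^*(v)$ be the distance from checkpoint 0 to $v$ when the edges of $E$ have weight 0. Splitting paths at their $E$-edges and using (8), we obtain, for markers $v$,

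$$d^*(v)\le36D_E(v),\qquad D_E(v)\le d^*(v)\ \text{ if }d^*(v)\le B.$$

Cut the graph into $1/\theta$ segments of length $2^\beta$. Apply Lemma 5 to each, with $K=775/\theta$. Estimate $d^*(v)$ by chaining the tables, using $a^*$ in the last partial segment.

If $d^*(v)\le B$, a shortest path to $v$ has $a^*$-cost at most $775B=K2^\beta$. So item 3 of Lemma 5 applies in every segment, and the expected positive error is $O(\theta B)$. Hence a marker with $D_E(v)\le B/600$ gets an estimate of at most $B/8$ with probability at least $1/2$.

Repeat $\beta^3$ times, and accept $v$ if some estimate is at most $B/8$. By a union bound, all answers are correct except with probability $o(1/L)$. Abort before the price exceeds $200L$ times the bound on its expectation. A sufficiently large exponent in Lemma 5 gives the claimed price. ∎

Run these trees for all offsets. Then search with accuracy 1, with initial value $M/4$ at every accepted marker. By (9), this yields upper bounds on $r_0$.

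By (10), $v^*$ is accepted, and it lies within $O(\theta M)$ units of the end. By (7), the bound obtained at $y$ is $M/4+O(\theta M)\le M/2$. Adding $\psi(y)$ gives an answer with error at most $M/2$. Taking the minimum of all our answers solves the task, with total failure probability below $0.1$.

### 4.5 Price and time

Counting offsets and repetitions, every node takes part in at most $R=\beta^{O(1)}$ recursive calls, even if all rectangles are opened. The exponent in $R$ is absolute. Enlarging it if necessary, the calls fall into three classes:

| Accuracy | Sum of the prices of their regions | Largest price of a region |
|---|---|---|
| $1$ | $\le R\mu$ | $\le\mu$ |
| $1/2$ (bundles) | $\le R\mu$ | $\le2^{-\beta^2}\mu$ |
| $\theta$ (opened rectangles) | $\le R\beta^{-j}\mu$ | $\le\mu$ |

Apply (3) inductively, using $\Lambda^\delta=2$. The total price opened is at most (3) multiplied by

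$$2R\Big[(1-\theta^2/3)^C+2^C\,2^{-\delta\beta^2/12}+\theta^{-C}\beta^{-j}\Big].$$

Choose $C=\lceil3\theta^{-2}\ln(6R)\rceil$, so that the first term contributes at most $1/3$. Both $2^C$ and $\theta^{-C}$ are then bounded by a power of $\beta$ whose exponent depends only on $\theta$. So we can choose $j$, depending only on $\theta$, such that the third term contributes at most $1/3$ for large $\beta$. Since $\delta\beta^2=\Omega(\beta)$, the second does too. Fixing such a $\beta$ proves (3).

Outside its recursive calls, the algorithm makes a constant number of passes, each taking time $\tilde O(s)$. The recursive instances have total size at most $Rs$, and $R\le\sqrt\Lambda$ for large $\beta$. The total time is $\tilde O(sR^{\log_\Lambda\ell})=\tilde O(s\sqrt\ell)$. ∎

## 5. From tiles to grids

Consider a grid with nonnegative edge weights whose numbers of rows and columns sum to $n$. Cut the rows and the columns into *runs* of length at most $\rho$. A *box* is the product of two runs.

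**Proposition 9.** There is a constant $\delta_1>0$ such that the following holds for $1\le\rho,1/\varepsilon\le n^{\delta_1}$ and $\Delta>0$. Suppose we are given a list of *allowed* boxes of total perimeter $O(n^2/\rho)$. Each comes with a number $b\ge0$ such that every edge with head in the box has weight in $[b,b+\Delta]$. Let $\mathrm{OPT}$ be the least cost of a corner-to-corner path within allowed boxes.

In time $\tilde O(n^2/\rho)$, we can either report that no such path exists or, with high probability, find a corner-to-corner path of cost at most $(1+\varepsilon)\mathrm{OPT}+\varepsilon\Delta n$.

*Proof.* Delete all other boxes, and test reachability along box boundaries. Let $\ell=\Theta(\sqrt n)$ be a power of $\Lambda$. Choose as layers $\ell+1$ nearly equally spaced antidiagonals, including the two corners, each ordered by column. Subdivide every diagonal edge that jumps over a layer, putting its weight on the second half.

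Consecutive layers enclose a *strip*. A path crosses a strip in at most $h=O(n/\ell)$ edges. Let $d_b$ denote distance when each edge weight is replaced by the number $b$ of its box. Within a strip, the true distance lies in $[d_b,d_b+\Delta h]$.

The *skeleton* consists of the subdivision vertices, all vertices of boxes within two antidiagonals of a layer, and the boundary vertices of the other boxes. Its size is $O(n^2/\rho+\ell n\rho)=O(n^2/\rho)$.

Put $\kappa=\Delta h/\varepsilon$, and choose $H>4\kappa+3n(\max b+\Delta)$. Identify the vertices of each layer with consecutive integers.

**Lemma 10.** Let $c(t)$ be one of $0$, $H|t|$ and $H\max(0,\pm t)$. After preprocessing a strip in time near-linear in its skeleton, we can evaluate

$$D(x,z)=\min_{x'}\big(c(x-x')+d_b(x',z)\big)$$

in $\tilde O(1)$ time, for $x$ on the first layer and $z$ in the skeleton. We can also evaluate $\min_{y'}(D(x,y')+H|y-y'|)$ for $y$ on the last layer. The same holds backward in time. It also holds for the true weights on any subgraph, if all its vertices count as skeleton.

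*Proof.* Discard unreachable vertices. Call a sequence of vertices a *chain* if its rows are nonincreasing and its columns are nondecreasing.

If $x<x'$ and $u$ precedes $u'$ in a chain, then any paths $x\to u'$ and $x'\to u$ meet. Indeed, they have changed order by the earlier of the antidiagonals of $u$ and $u'$. Thus $d_b$ is Monge from the first layer to any chain. Since $c$ is convex, so is $D$.

Consequently, let $S$ precede $S'$ in a chain, and let $e_u$ be any constants. Then

$$\min_{u\in S}(D(x,u)+e_u)-\min_{u\in S'}(D(x,u)+e_u)$$

is nondecreasing in $x$.

We express all required values by a circuit with inputs $-Hx$, $0$ and $Hx$. Each gate takes the minimum or maximum of two earlier values shifted by constants. The difference of its two operands will be monotone in $x$, in a known direction.

- Each $c(x-x')$ is one gate.
- Consider a vertex in a box near a layer, or on the top or left side of a box. It takes a minimum over at most three in-neighbours, which form a chain. Subdivision vertices are handled likewise.
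- Any other skeleton vertex $v$ minimizes $D(x,u)+b\|v-u\|_\infty$ over those $u$ on the left and top sides of its box that can reach it. These sides form a chain. The added term has $O(1)$ affine pieces along it, with slopes in $\{0,\pm b\}$. Three range-minimum trees per box therefore give $O(\log 2\rho)$ gates per vertex.
- The final minimization over $y'$ uses prefix and suffix minima.

Now bisect the range of $x$. At each interval, evaluate its unresolved gates at the midpoint. By monotonicity, the choice made by each gate is then fixed throughout one half. In that half, replace the gate by a pointer to an unresolved gate or an input, plus a constant.

Each gate stays unresolved in only one interval per depth, so preprocessing is near-linear. A query follows $O(\log n)$ pointers. ∎

We now build a tiled instance. For consecutive layers, put

$$a(x,y)=\Delta h+\min_{x',y'}\big(H|x-x'|+d_b(x',y')+H|y'-y|\big).$$

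These matrices are finite and Monge, and Lemma 10 gives access to them.

In a strip, call a target $y$ *live* if $\min_xd_b(x,y)\le\kappa$. For a skeleton vertex $z$, let $I_t(z)$ be the interval of live targets between the leftmost and rightmost targets within $d_b$-distance $t$ of $z$. For $t\le2\kappa$, binary search with the backward, one-sided versions of Lemma 10 finds this interval.

Apply Lemma 3 with $F(x)=I_{2\kappa}(x)$, and use its rectangles as tiles. By the exact Monge version of (2), $a\le4\kappa$ on every tile.

For a tile $T=X\times Y$, let $S_T$ be the set of skeleton vertices $z$ for which $I_\kappa(z)$ needs $T$. Let $G_T$ be the part of the strip consisting of $X$, $Y$, and all boxes meeting $S_T$. Define $m_T$ by the formula for $a$, with true distances in $G_T$ in place of $d_b$ and without the term $\Delta h$. If no path crosses $G_T$, put $m_T=4\kappa$.

Set $\mu(T)=\rho^2|S_T|+|X|+|Y|$. By Lemma 10, opening $T$ takes time $\tilde O(\mu(T))$. Dividing all weights by $4\kappa$ gives a tiled instance of size $\tilde O(n^{3/2})$ and total price $\mu=\tilde O(\rho n^2)$. We continue to state costs without this division.

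Any path of cost below $H$ in the tiled instance corresponds to a grid path of no greater cost. Conversely, consider a crossing of a strip, from $x$ to $y$, by the optimal allowed path.

- If it costs more than $\kappa$, then $a(x,y)$ is at most $1+\varepsilon$ times its cost.
- Otherwise each of its skeleton vertices $z$ satisfies $y\in I_\kappa(z)\subseteq F(x)$. Every box it visits contains such a vertex. So the crossing lies in $G_T$ for the tile containing $(x,y)$, and $w(x,y)$ is at most its cost.

Hence the tiled optimum is at most $(1+\varepsilon)\mathrm{OPT}$.

To recover a path, choose $\rho+1$ nearly equally spaced layers, including the first and last, and go through them backward. Given the vertex $v$ chosen on one, estimate distances from the source and to $v$ by Theorem 4. Use accuracy $\varepsilon_1=\Theta(\varepsilon^2/\rho)$ and medians of $O(\log n)$ runs. On the preceding chosen layer, pick a vertex minimizing the sum of the two estimates.

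These choices lose at most $2\rho\cdot4\kappa\varepsilon_1\ell\le\varepsilon\Delta n$ in total, for a suitable constant in $\varepsilon_1$. Join consecutive chosen vertices by ordinary dynamic programming, in total time $O(n^2/\rho)$.

Since $\mu\le n^3$, we have $\mu^{\delta/12}\ell^{-\delta}=O(n^{-\delta/4})$. All runs of Theorem 4, including opening tiles, therefore take time

$$\tilde O\big(\rho n^{7/4}+\rho^2n^{2-\delta/4}(\rho/\varepsilon^2)^C\big).$$

This is $O(n^2/\rho)$ when $\delta_1$ is sufficiently small. ∎

## 6. Proofs of the main theorems

Put $\rho=\lfloor n^{\delta_1/3}\rfloor$ and $\eta=\delta_1/4$.

### Proof of Theorem 1

Write $D^*=\mathrm{DTW}(P,Q)$, and define the arc lengths

$$s_i=\sum_{k<i}d(p_k,p_{k+1}),\qquad t_j=\sum_{k<j}d(q_k,q_{k+1}).$$

By the triangle inequality, a step $(i,j)\to(i',j')$ changes $s_i-t_j$ by at most $d(p_i,q_j)+d(p_{i'},q_{j'})$. So an optimal traversal stays in the band

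$$|s_i-t_j|\le2D^*.\tag{11}$$

**A crude estimate.** Every vertex $(i,j)$ of the band, other than the last corner, has a successor in the band. This is clear if $s_{i+1}\le t_j+2D^*$ or $t_{j+1}\le s_i+2D^*$. One of these holds in the last row or column, because the optimal traversal visits every row and column.

If neither holds, the optimal traversal pairs $i+1$ with an index greater than $j$, and pairs $j+1$ with an index greater than $i$. Then $(i+1,j+1)$ satisfies (11).

Thus the greedy traversal, which always takes a successor minimizing $|s_i-t_j|$, stays in the band. For a vertex $(i,j)$ on it, take $(i,j')$ on the optimal traversal. Then

$$d(p_i,q_j)\le d(p_i,q_{j'})+|t_{j'}-t_j|\le5D^*.$$

So the greedy cost lies in $[D^*,5nD^*]$. If it is zero, we are done. Otherwise it gives $O(\log n)$ guesses $D$, one of which lies in $[D^*,2D^*]$.

**Solving one guess.** Put $u=\rho D/n$. Cut $P$ after every $\rho$ points, and also whenever $\lfloor s_i/u\rfloor$ changes. Cut $Q$ in the same way. Each run has arc length, and hence diameter, at most $u$.

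Allow a box if the arc lengths at the starts of its two runs differ by at most $2D+u$. Each run belongs to $O(n/\rho+D/u)=O(n/\rho)$ allowed boxes. Their total perimeter is therefore $O(n^2/\rho)$. If $D\ge D^*$, then by (11) they contain an optimal traversal.

Give each edge entering $(i,j)$ the weight $d(p_i,q_j)$. Within a box, these weights are within $2u$ of the distance at its first vertex. Apply Proposition 9 with $\Delta=4u$ and accuracy $\varepsilon/(9\rho)$. For the correct guess, adding the cost $d(p_1,q_1)$ of the first vertex gives a traversal of cost at most

$$(1+\varepsilon/9)D^*+4\varepsilon D/9\le(1+\varepsilon)D^*.$$

Return the cheapest traversal found. The total time is $\tilde O(n^2/\rho)=O(n^{2-\eta})$. ∎

### Proof of Theorem 2

(a) We use Kuszmaul's reduction [13]. Insert the gap symbol $\bot$ before, between and after the letters of both strings. The DTW distance of the padded strings equals the edit distance.

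For completeness, an alignment directly gives a traversal of equal cost. Conversely, some optimal traversal splits into groups that match one symbol with consecutive symbols of the other string. Turn each group into at most one substitution, together with insertions and deletions. Each further letter $y$ matched to a letter $x$ is paid for by $d(y,\bot)\le d(y,x)+d(x,\bot)$, using the gap before $y$. Now apply Theorem 1.

(b) Apply Proposition 9 with runs of length $\rho$, all boxes allowed, $b=0$, $\Delta=1$ and accuracy $\varepsilon/2$. Since $\mathrm{OPT}\le n$, the error is at most $\varepsilon n$. This works for every $\varepsilon\ge2n^{-\delta_1}$.

(c) In the LCS grid, give horizontal and vertical edges weight $1/2$, matching diagonals weight 0, and other diagonals weight 1. A path with $k$ matches costs $n/2-k$. By the proof of (b), we can find a common subsequence within additive error $\varepsilon n^{1-\eta}$ of optimal. This suffices if $\mathrm{LCS}\ge n^{1-\eta}$.

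Otherwise Hirschberg's exact algorithm [12], which takes time $O(n\cdot\mathrm{LCS}+n\log n)$, finishes in time $O(n^{2-\eta})$. Run both, stopping the exact algorithm at this bound, and return the longer subsequence. ∎
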